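\documentclass{article}
\usepackage[a4paper, total={6in, 8.6in}]{geometry}
\usepackage{amsmath,amssymb,amsthm,enumitem,hyperref}
\numberwithin{equation}{section}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{definition}[theorem]{Definition}
\renewcommand{\epsilon}{\varepsilon}
\renewcommand{\Re}{\operatorname{Re}}
\renewcommand{\Im}{\operatorname{Im}}
\newcommand{\M}{\mathcal M}
\newcommand{\X}{\mathcal X}
\newcommand{\Hol}{\mathcal O}
\newcommand{\cc}{\mathsf c}
\newcommand{\Hb}{$\mathrm H_1$}
\newcommand{\Hi}{$\mathrm H_2$}
\newcommand{\Ha}{$\mathrm H_{\rm an}$}

\title{The minimal time of observability on analytic almost-Riemannian manifolds of any dimension}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{document}
\maketitle

\begin{abstract}
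We compute the minimal time of observability of the heat equation for metrics of the form $dx^2+x^{-2}\sigma(x,y)$, in any dimension and without separation of variables. The coefficients are analytic along the singular hypersurface. The measure may vanish or blow up there like any power of the distance, which includes the Laplace-Beltrami operator. When the observation begins at a hypersurface close to the singular set, the minimal time is $D/(2(1+\nu))$. Here $\nu$ depends only on the order of the measure, and $D$ is the largest imaginary distance at which complex null geodesics issued from that hypersurface reach the complexified singular set. Observing one side of an interior singularity is enough. On surfaces, the result holds up to the radius of analyticity of the coefficients.
\end{abstract}

\tableofcontents

\section{Introduction}

We determine the minimal time of observability of the heat equation on almost-Riemannian manifolds for which no Fourier decomposition is available. For the separated operator $-\partial_x^2-x^2\Delta_y+(\nu^2-1/4)/x^2$, observed from a strip at distance $a$ from the singularity, Vanlaere \cite{V} obtained the time $a^2/(4(1+\nu))$. In \cite[Section 7]{V} he raised the problem of general metrics, and conjectured that the time depends on the measure. Boulard, Hayat and Tr\'elat \cite{BHT} have since treated analytic surfaces with a smooth measure, observed on both sides of a thin collar.

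We give a formula for analytic structures of any dimension, with smooth or singular measures, and with observation on one side only.

\subsection{Setting and main results in arbitrary dimension}

Let $\M$ be a compact connected smooth manifold of dimension $n+1\geq2$, possibly with boundary. Let $Z\subset\M$ be a compact hypersurface without boundary, with a collar $I\times Z\ni(x,y)$. We consider a Riemannian metric $g$ and a smooth positive measure $\mu$ on $\M\setminus Z$, given in the collar by
\begin{equation}\label{metric}
g=m^2\big(dx^2+x^{-2}\sigma_x\big),\qquad \mu=|x|^\alpha e^{\varphi}\,dx\,dy .
\end{equation}
Here $(\sigma_x)_{x\in I}$ is a smooth family of metrics on $Z$, $dy$ is the volume of $\sigma_0$, and $m>0$ and $\varphi$ are smooth real functions with $m(0,\cdot)=1$. The metrics of \cite[Section 7]{V} with $\gamma=1$ correspond to $m=1$. We assume one of the following.
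\begin{itemize}
\item[\Hb] $Z\subset\partial\M$, $I=[0,L]$, and $\alpha\in\mathbb R$. We set $\nu=|\alpha-1|/2$.
\item[\Hi] $Z$ is interior, $I=[-L,L]$, and $\alpha=0$. We set $\nu=-1/2$.
\end{itemize}
If $(Z,\sigma_0)$ is real analytic, its Grauert tube is the complex manifold
\[
Z_R=\{\exp_y(ibe):\ y\in Z,\ |e|_{\sigma_0}=1,\ 0\le b<R\},
\]
and $r(\exp_y(ibe))=b$ is the imaginary distance to $Z$ (see Section \ref{sec:tubes}). Throughout the paper we also assume the following.
\begin{itemize}
\item[\Ha] $(Z,\sigma_0)$ is real analytic. For some $R>0$, the functions $\log m$ and $\varphi$, and the dual metric $p(x,y,\eta)=|\eta|^2_{\sigma_x}$, extend smoothly to $I\times Z_R$, holomorphically in $z\in Z_R$.
\end{itemize}
No analyticity is needed in $x$, or outside the collar.

Let $G$ be the Friedrichs extension in $L^2(\M,\mu)$ of $-\operatorname{div}_\mu\nabla_g$, defined on $C_c^\infty(\M\setminus\partial\M)$. The system of interest is
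\begin{equation}\label{heat}
\partial_tu+Gu=0,\qquad u(0)=u_0\in L^2(\M,\mu).
\end{equation}
The Laplace-Beltrami operator falls under \Hb, with $\alpha=-n$ and $\nu=(n+1)/2$. The singular Grushin operator above is unitarily equivalent to the case $m=1$, $\varphi=0$, $\sigma_x=\sigma_0$, $\alpha=1+2\nu$.

\begin{definition}[Observability]
System \eqref{heat} is observable in time $T$ from an open set $\omega\subset\M$ if, for some $C>0$ and all $u_0$,
\[
\|e^{-TG}u_0\|_{L^2(\M)}^2\le C\int_0^T\|e^{-tG}u_0\|^2_{L^2(\omega)}\,dt .
\]
The infimum of these times is denoted by $T(\omega)\in[0,\infty]$.
\end{definition}

We write $s=x^2/2$ and $h(x,z,\zeta)=\sqrt{p(x,z,\zeta)}$, with $\Re h\geq0$. For $x\geq0$, a \emph{ray} is a solution in $T^*Z_R$ of
\begin{equation}\label{ray}
\frac{dz}{ds}=-i\,\partial_\zeta h,\qquad \frac{d\zeta}{ds}=i\,\partial_zh .
\end{equation}
The covector $\zeta\,dz+ih\,ds$ is null for $g$, so rays are complex null geodesics. Let $f\in C^2(Z)$ be positive and small, and let $\Sigma=\{x>0,\ s=f(y)\}$. A ray is \emph{issued from} $\Sigma$ if, for some $y\in Z$,
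\begin{equation}\label{init}
z=y,\qquad \Im\zeta=-df(y),\qquad \Re h=1
\end{equation}
at $s=f(y)$. Up to normalization, this says that the ray starts at a real point of $\Sigma$ with real tangential momentum. We follow these rays down to $s=0$ and set
\[
D(\Sigma)=\max\{\,r(z(0)):\ (z,\zeta)\text{ is a ray issued from }\Sigma\,\}.
\]

\begin{theorem}\label{thm:main}
Assume \Hb\ or \Hi. There exists $\epsilon_0>0$ such that the following holds for every positive $f$ with $\|f\|_{C^2(Z)}\le\epsilon_0$. Let $\omega$ be an open set that
\begin{enumerate}[label=(\alph*)]
\item contains $\{x>0,\ f<s<f+d_0\}$ for some $d_0>0$,
\item does not meet $\{x\geq0,\ s<f\}\cup\{x\le0,\ s<2f\}$.
\end{enumerate}
Then
\[
T(\omega)=\frac{D(\Sigma)}{2(1+\nu)} .
\]
The upper bound requires only (a), and the lower bound only (b).
\end{theorem}

When $m=1$, $|x|$ is the distance to $Z$, and a constant $f$ gives the following.

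\begin{corollary}\label{cor:strip}
Let $\mathsf k$ be the minimum of $\partial_x\sigma_x|_{x=0}(e,e)$ over the unit tangent bundle of $(Z,\sigma_0)$. For $a$ small and any $a'\in(a,L)$,
\[
T(\{a<x<a'\})=\frac{D(\{x=a\})}{2(1+\nu)}=\frac{a^2}{4(1+\nu)}\Big(1-\frac{\mathsf k}{3}\,a+O(a^2)\Big).
\]
\end{corollary}

For the Laplace-Beltrami operator, the value $a^2/(6+2n)$ of \cite{V} is therefore the leading term for every analytic metric. It is not the exact time when $\mathsf k\neq0$. Theorem \ref{thm:main} also describes the dependence on the measure conjectured in \cite{V}: the time depends on $\alpha$ through the factor $1+\nu$, and it does not depend on $\varphi$. It does not depend on the conformal factor $m$ either.

\subsection{Setting and main results on surfaces}

Let $n=1$ and $Z=\mathbb R/\ell\mathbb Z$. Near $Z$, an analytic metric \eqref{metric} can be written in the isothermal form
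\begin{equation}\label{iso}
g=m(x,y)^2\big(dx^2+x^{-2}dy^2\big),\qquad m(0,\cdot)=1,
\end{equation}
by using the phase coordinates of \cite[Section 3]{BHT}. We assume \eqref{iso} in the collar. Then $Z_R=\{|\Im z|<R\}$, and we set $\tau_0=\min(R,L^2/2)$. A \emph{loop} is a smooth simple closed curve in $\{s<\tau_0\}\setminus\partial\M$ that is homotopic to $Z$ in the collar. With $\inf\emptyset=\infty$, define
\[
\underline s(\omega)=\sup_{y}\ \inf\{x^2/2:(x,y)\in\overline\omega\},\qquad
\overline s(\omega)=\sup_y\ \inf_{\text{loops }\Gamma\subset\omega}\ \max\{x^2/2:(x,y)\in\Gamma\}.
\]

\begin{theorem}\label{thm:surf}
Assume \eqref{iso}, and \Hb\ or \Hi. For every open set $\omega$,
\[
\min(\underline s(\omega),\tau_0)\le 2(1+\nu)\,T(\omega)\le\overline s(\omega).
\]
\end{theorem}

The bounds coincide in the standard configurations, for continuous profiles with graphs in $\{s<\tau_0\}$. For a band $\omega=\{\gamma_1(y)<x<\gamma_2(y)\}$ with $\gamma_1<\gamma_2$,
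\[
T(\omega)=\frac{\max(0,\max\gamma_1,-\min\gamma_2)^2}{4(1+\nu)}.
\]
Under \Hi, the complement of $\{-\rho_-(y)\le x\le\rho_+(y)\}$, with $\rho_\pm\geq0$, has minimal time $\frac12\max_y\min(\rho_-,\rho_+)^2$.

When the coefficients do not depend on $y$, the radius $R$ is arbitrary. For the frame $\partial_x$, $q(x)\partial_y$, the isothermal height is $q'(0)^{-1}\int_0^xq$. After an odd reflection in $y$, Theorem \ref{thm:surf} thus shows that the lower bound of \cite[Theorem 1.6]{V} is sharp for smooth $q$, whether or not $q$ is monotone.

\subsection{Comments on the results and the literature}

Observability is dual to null-controllability with $L^2$ controls supported in $\omega$ \cite[Theorem 2.44]{Coron}. Our theorems therefore also give minimal times of null-controllability.

A positive minimal time for the Grushin equation was discovered in \cite{BCG} and computed in \cite{BMM,BDE}. Non-rectangular sets are studied in \cite{K,DK,DKR}, multi-dimensional normal variables in \cite{DT}, and inverse-square potentials in \cite{CG,V,V3}. All these works separate variables, as do the lower bounds on surfaces of \cite{V2}. For general analytic structures, \cite{LL} gives quantitative approximate controllability.

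The closest work is \cite{BHT}. It identifies the isothermal height as the relevant quantity on surfaces, and proves the above formula in $\rho_\pm$ for sufficiently thin collars and a smooth measure. It also allows other singular points inside $\omega$, and bounds the time for sets with holes. Theorem \ref{thm:surf} replaces thinness by the explicit range $s<\tau_0$, allows singular measures, and removes the need to observe on both sides. In higher dimension there are no isothermal coordinates, and the attenuation of a wave depends on its direction. We know of no earlier exact time for non-separated metrics with $n\geq2$.

Our method differs from that of \cite{BHT}, which combines Carleman estimates with approximate solutions. It draws on several classical ideas. Building controls from a sideways Cauchy problem in Gevrey classes is the method of Littman \cite{Lit} and of the flatness approach \cite{MRR}. Proposition \ref{prop:slow} is a quantitative, degenerate analogue of Zerner's theorem \cite{Zer}. Proposition \ref{prop:fast} is a Fuchsian Cauchy theorem in the spirit of \cite{BG}, with a precise domain. Proposition \ref{prop:growth} is an analogue of Boutet de Monvel's theorem \cite{BdM}. A curvature correction similar to that of Corollary \ref{cor:strip} appears in the decay of Steklov eigenfunctions \cite{GT}.

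\subsection{Structure of the paper}

Section \ref{sec:prelim} introduces the operators and the complex domains, and Section \ref{sec:sketch} outlines the argument. Section \ref{sec:ext} proves the extension theorems. Section \ref{sec:spec} determines the growth of eigenfunctions in the complex domain. The theorems are proved in Section \ref{sec:proofs}, and Section \ref{sec:open} lists open problems.

\section{Well-posedness and complexification}\label{sec:prelim}

\subsection{Well-posedness}

Set $\beta=1+2\nu$ and $\cc=1+\beta=2(1+\nu)$. Thus $\beta\geq1$ under \Hb, and $\beta=0$ under \Hi. We conjugate $G$ by a positive function equal to $|x|^{(\alpha-\beta)/2}e^{\varphi/2}/m$ in the collar, and keep the notation $G$. This does not change $T(\omega)$. In the collar the measure becomes $m^2|x|^\beta dx\,dy$, and
\begin{equation}\label{P}
P_\lambda:=m^2(G-\lambda)=-\kappa^{-\beta}\partial_x\kappa^\beta\partial_x+B_\lambda,\qquad B_\lambda=\kappa^2A+V-\lambda m^2,
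\end{equation}
with $\kappa=|x|$. Here $A$ is a second-order operator in $y$ with principal symbol $p$. All coefficients are holomorphic in $z$, and locally uniformly in $z$,
\[
|V|\le C(1+\beta/\kappa).
\]
Indeed $(\alpha-\beta)/2\in\{0,1-\beta\}$, so the conjugation creates no term in $x^{-2}$.

For $u$ in the form domain and compactly supported in the collar, integration by parts in $x$ gives, in $L^2(|x|^\beta dx\,dy)$,
\begin{equation}\label{uncert}
\|u\|^2\le2\|xu\|\,\|\partial_xu\|,\qquad \beta\,\||x|^{-1/2}u\|^2\le2\|u\|\,\|\partial_xu\| .
\end{equation}
In particular $V$ is form-bounded with relative bound zero. Lipschitz functions supported in the collar belong to the form domain; under \Hb\ this follows by a logarithmic cutoff, since $\beta\geq1$. Adding a constant to $G$, we assume $G\geq1$.

The mass of $u$ in $\{|x|<\delta\}$ is at most $C\delta\|G^{1/2}u\|^2$, by \eqref{uncert} or by the Sobolev embedding in $x$. Its $H^1$ norm on the complement is at most $C\delta^{-C}\|G^{1/2}u\|$. Hence $G$ has an orthonormal basis of eigenfunctions $\phi_j$, with eigenvalues $\lambda_j$. Taking $\delta$ of order $1/\lambda$ in the min-max principle gives
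\begin{equation}\label{count}
\dim\mathcal H_\lambda\le C\lambda^C,\qquad \mathcal H_\lambda:=\operatorname{span}\{\phi_j:\lambda_j\le\lambda\}.
\end{equation}

\subsection{An elliptic regularization}\label{sec:reg}

For small $\epsilon>0$, let $\kappa_\epsilon$ be smooth, even and positive, with $\kappa_\epsilon=|x|$ for $|x|\geq\epsilon$ and $|x|\le\kappa_\epsilon\le\epsilon$ otherwise. We define an operator $\widetilde G$ on a compact connected manifold $\widetilde\M$ by taking $\kappa=\kappa_\epsilon$ in \eqref{P}. Under \Hi, $\widetilde\M=\M$. Under \Hb, $\widetilde\M$ is the double of $\M$ along $Z$, the coefficients $A,V,m$ are evaluated at $\kappa_\epsilon(x)$, and functions and sets are extended evenly in $x$.

The operator $\widetilde G$ is smooth, elliptic and self-adjoint, with Dirichlet conditions on $\partial\widetilde\M$. It equals $G$ outside $\{|x|<\epsilon\}$. By \cite{LR,FI}, the heat equation of such an operator is null-controllable in any positive time from any nonempty open set.

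\subsection{Grauert tubes and barriers}\label{sec:tubes}

The following facts \cite{GS,LS} hold for small $R$, and for all $R$ if $Z$ is a circle. We take $R$ such that they hold.
\begin{itemize}
\item The map $(y,v)\mapsto\exp_y(iv)$ is a diffeomorphism from $\{|v|<R\}\subset TZ$ onto the Stein manifold $Z_R$. We write $\pi(\exp_y(iv))=y$.
\item Each unit-speed geodesic $\gamma$ extends holomorphically, with $\gamma(t+ib)=\exp_{\gamma(t)}(ib\gamma'(t))$.
\item One has $p(0,z,2i\partial r)=1$ where $r>0$.
\end{itemize}
Here $\partial$ is the holomorphic differential in $z$. For real $\Psi$, the covector $\zeta=2i\partial\Psi$ is characterized by $d_z\Psi=\Im(\zeta\,dz)$.

We call $b\mapsto\exp_y(ibe)$ a \emph{radial curve}. Let $\X=\{x\in I:|x|<L\}\times Z_R$. Its \emph{real points} are those where $r=0$. For $\Omega\subset\X$, let $\Hol(\Omega)$ be the space of continuous functions on $\Omega$ that are holomorphic in $z$. A solution of $P_\lambda v=F$ in $\Hol(\Omega)$ is understood to be $C^2$ in $x$, except at $x=0$ for $G$ under \Hb.

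\begin{definition}[Barriers]
A continuous function $\Psi:\X\to\mathbb R$ is a \emph{slow barrier} if
\begin{enumerate}[label=(\roman*)]
\item $K_\Psi=\{\Psi\le0\}$ is compact, and $\Psi$ increases strictly along radial curves;
\item $\Psi$ is a $C^1$ function of $(s,z)$ on each of the sets $\{\pm x\geq0,\ r>0\}$;
\item on $K_\Psi\cap\{r>0\}$ its differential is bounded and, for some $c_0>0$,
\[
|\partial_s\Psi|+c_0\le\Re h(x,z,2i\partial\Psi).
\]
\end{enumerate}
A $C^1$ function $\Phi(x,z)$ on $\X\cap\{x\geq0\}$ is a \emph{fast barrier} if, for some $c_0>0$, the set $\{\Phi\le c_0\}$ is compact and on this set
\[
\partial_x\Phi\geq x\,\Re h(x,z,2i\partial\Phi)+c_0 .
\]
\end{definition}

By uniform continuity, a slow barrier also satisfies (iii) for the symbol of $\widetilde G$, with $c_0/2$, once $\epsilon$ is small. We always take $\epsilon$ this small. Extensions from real points to $\{\Psi<0\}$ are analytic continuations along radial curves. They are therefore single-valued and independent of the barrier.

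\section{Sketch of proofs}\label{sec:sketch}

\subsection{Upper bound on the minimal time}

We construct a control in three steps.
\begin{enumerate}[label=(\roman*)]
\item After a free evolution of duration $T$, the state is holomorphic near $x=0$ in the tube $\{r<\cc T\}$.
\item We drive this state to zero in a short time for the elliptic operator $\widetilde G$. This solves the problem for $G$ up to a source supported in $\{|x|\le2\epsilon\}$. Slow barriers show that the source is holomorphic near the domain enclosed by the endpoints of the rays, provided that $\cc T>D(\Sigma)$.
\item We remove the source by solving a Cauchy problem in $x$. Fast barriers show that its solution exists slightly beyond $\Sigma$, where it is cut off inside $\omega$.
\end{enumerate}
The last two steps are carried out after a Laplace transform in time. They cost a factor $e^{C|\lambda|^{2/3}}$, which a Gevrey multiplier absorbs.

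\subsection{Lower bound on the minimal time}

States produced from $\omega$ are holomorphic, at $x=0$, in the domain enclosed by the endpoints of the rays. If the system is null-controllable in time $T$, the same is true of all free solutions after time $T$. This bounds the growth of the functions of $\mathcal H_\lambda$ in that domain. If $\cc T<D(\Sigma)$, the bound propagates along complexified geodesics of $Z$, and it forces $\mathcal H_\lambda$ to be almost orthogonal to a coherent state of energy less than $\lambda$. This is a contradiction.

\section{Holomorphic extension of solutions}\label{sec:ext}

In Sections \ref{sec:crude} and \ref{sec:slow}, $P_\lambda$ is associated with either $G$ or $\widetilde G$. We set $\Lambda=1+|\lambda|$ for $G$ and $\Lambda=1+|\lambda|^{1/2}$ for $\widetilde G$. Constants may depend on $\epsilon$.

\subsection{Extension near the real points}\label{sec:crude}

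\begin{lemma}\label{lem:crude}
Let $K$ be a compact set of real points, $\mathcal U\subset\X$ a neighborhood of $K$, and $\delta>0$. There exist a neighborhood $\mathcal U'$ of $K$ and $C>0$ with the following property. Let $\lambda\in\mathbb C$, let $F\in\Hol(\mathcal U)$ be bounded, and let $v$ belong to the domain of the operator, with $P_\lambda v=F$ at the real points of $\mathcal U$. Then $v$ extends to a solution in $\Hol(\mathcal U')$, and
\[
\sup_{\mathcal U'}|v|\le Ce^{\delta\Lambda}M,\qquad M:=\|v\|_{L^2}+\sup_{\mathcal U}|F| .
\]
\end{lemma}

\begin{proof}
We use the iteration of Morrey and Nirenberg \cite{MN}, in an analytic chart of $Z$ near a point of $K$. Norms are those of $L^2(\kappa^\beta dx\,dy)$. Put $\mathsf q=1+|\lambda|+\beta/\kappa$ and $\mathsf Du=(\partial_xu,\kappa\nabla_yu)$. For every $\delta'>0$ and compactly supported $u$,
\begin{equation}\label{absorb}
\|\mathsf q^{1/2}u\|\le\delta'\|\partial_xu\|+C_{\delta'}\Lambda\|\kappa u\| .
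\end{equation}
This follows from \eqref{uncert} for $G$, and is immediate for $\widetilde G$.

Take a cutoff $0\le\chi\le1$, equal to $1$ near the point, with $|\partial_x\chi|\le C\kappa$. Set $E_{-1}=CM$ and
\[
E_l=\max_{|\mathbf a|=l}\big(\|\chi^{l+1}\mathsf D\partial_y^{\mathbf a}v\|+\|\chi^{l+1}\mathsf q^{1/2}\partial^{\mathbf a}_yv\|\big),\qquad
R_l=\sum_{j=1}^lC^j\frac{l!}{(l-j)!}E_{l-j}+C^{l+1}l!\,M .
\]
Let $u=\partial_y^{\mathbf a}v$ with $|\mathbf a|=l$, so that $\|\chi^l\kappa u\|\le E_{l-1}$. Write the principal part of $A$ in divergence form, apply $\partial_y^{\mathbf a}$ to the equation, and test against $\chi^{2l+2}u$. The Cauchy estimates for the coefficients give
\[
\|\chi^{l+1}\mathsf Du\|^2\le C\|\chi^{l+1}\mathsf q^{1/2}u\|^2+C(l+1)E_{l-1}E_l+CR_l\big(E_l+(l+1)E_{l-1}\big).
\]
By \eqref{absorb}, $\|\chi^{l+1}\mathsf q^{1/2}u\|\le\delta'\|\chi^{l+1}\partial_xu\|+C_{\delta'}(l+\Lambda)E_{l-1}$. Therefore
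\[
E_l\le C\big((l+\Lambda)E_{l-1}+R_l\big).
\]
The same computation with one tangential difference quotient shows inductively that each $E_l$ is finite. By induction, $E_l\le C_1^{l+1}\Lambda(\Lambda+1)\cdots(\Lambda+l)M$.

We now use the Sobolev embedding in $y$ and sum the Taylor series. Near the point, $z\mapsto v(\cdot,z)$ is holomorphic with values in $H^1(\kappa^\beta dx)$. For $|\Im z|\le b\le b_0$ its norm is at most $C\Lambda^Ce^{Cb\Lambda}M$, where $b_0$ does not depend on $\lambda$. The equation persists by analytic continuation. Taking $b$ small proves the lemma, except near $x=0$ for $G$ under \Hb.

In that case the $H^1$ bound controls $x^{\beta/2}|v|$. Since $x^{-\beta}\notin L^2(x^\beta dx)$, the equation integrates to
\begin{equation}\label{integr}
\partial_xv(x,z)=x^{-\beta}\int_0^xt^\beta(B_\lambda v-F)(t,z)\,dt .
\end{equation}
A bound on $x^{\gamma}|v|$ with $0\le\gamma\le\beta/2$ thus gives a bound on $x^\gamma|\partial_xv|$, at the cost of a factor $C\Lambda$ and of a smaller neighborhood. This in turn bounds $x^{\max(\gamma-1/2,0)}|v|$. After finitely many steps, $v$ and $\partial_xv$ are bounded as required.
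\end{proof}

\subsection{Extension under a slow barrier}\label{sec:slow}

Fix a slow barrier $\Psi$. For $G$, fix also a compact set $Q\subset\mathbb C$, star-shaped about $0$, that meets none of the half-lines
\[
h(0,z,2i\partial\Psi)\cdot[\cc,\infty),\qquad (0,z)\in K_\Psi,\quad r(z)>0 .
\]
A pair $(\lambda,\xi)\in\mathbb C\times[0,\infty)$ is \emph{allowed} if $\lambda\in\xi Q$ in the case of $G$, and if $|\lambda|\le\xi^{3/2}$ in the case of $\widetilde G$. In both cases $\Lambda\le C(1+\xi)$.

For $\tau\le0$ and $N\geq1$, define on $\Omega_\tau=\{\Psi<\tau\}$
\begin{equation}\label{weights}
\rho=\tau-\Psi,\qquad w=\rho^Ne^{\xi\rho},\qquad k=\xi+N/\rho,\qquad \|v\|_\tau=\sup_{\Omega_\tau}w|v| .
\end{equation}
Note that $d\log w=k\,d\rho$. Set $\mathsf e=k+k^2\kappa^2+\beta/\kappa$.

\begin{lemma}[Maximum principle]\label{lem:max}
For every $r_0>0$ there exists $N$ such that, for all $\tau\le0$, all allowed $(\lambda,\xi)$, and every solution $v\in\Hol(\Omega_\tau)$ of $P_\lambda v=F$ with $\|v\|_\tau<\infty$,
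\[
\|v\|_\tau\le N\|F/\mathsf e\|_\tau+2\sup_{\Omega_\tau\cap\{r\le r_0\}}w|v| .
\]
\end{lemma}

\begin{proof}
Otherwise, for each integer $N$ there is a counterexample $v_N$, with parameters $\tau_N,\lambda_N,\xi_N$, such that $\|v_N\|_{\tau_N}=1$ and $w|P_{\lambda_N}v_N|\le\mathsf e/N$. Choose $(x_N,z_N)$ where $w|v_N|\geq1/2$. Then $r(z_N)>r_0$. Along a subsequence, these points converge to some $(x_*,z_*)\in K_\Psi$. Let $\zeta=2i\partial\Psi(x_*,z_*)$ and $h_*=h(x_*,z_*,\zeta)$. We use a chart near $z_*$.

Let $k_N=k(x_N,z_N)$, which tends to infinity. If $\rho$ changes by $O(1/k_N)$ from its value at $(x_N,z_N)$, then its relative change is $O(1/N)$. Such points lie in $\Omega_{\tau_N}$, they satisfy $k\sim k_N$, and
\begin{equation}\label{ratio}
|v_N(x,z)|\le2|v_N(x_N,z_N)|\exp\big(k_N(\Psi(x,z)-\Psi(x_N,z_N))+o(1)\big).
\end{equation}
After passing to a subsequence, there are two cases.

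\emph{Case 1: $k_N\kappa(x_N)^2\to\infty$.} This is always the case for $\widetilde G$. Put $l_N=k_N\kappa(x_N)$ and
\[
V_N(X,\mathsf z)=v_N(x_N+X/l_N,\ z_N+\mathsf z/k_N)\big/v_N(x_N,z_N).
\]
By \eqref{ratio} and the definition of a slow barrier, there is $0\le\gamma<\Re h_*$ such that
\[
|V_N|\le2\exp\big(\gamma|X|+\Im(\zeta\cdot\mathsf z)+o(1)\big)
\]
locally uniformly on $\mathbb R\times\mathbb C^n$. Divide the equation by $l_N^2$. On compact sets, $\kappa/\kappa(x_N)\to1$ and $\mathsf e/l_N^2\to1$. The quantities $\lambda_N/l_N^2$, $V/l_N^2$ and $\kappa'/(\kappa l_N)$ tend to zero.

The Cauchy estimates bound the derivatives in $\mathsf z$, and the equation then bounds those in $X$ up to order two. So a subsequence of $V_N$ converges locally uniformly. By Liouville's theorem, the limit has the form $Y(X)e^{-i\zeta\cdot\mathsf z}$, and
\[
Y''=h_*^2Y,\qquad Y(0)=1,\qquad |Y(X)|\le2e^{\gamma|X|}.
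\]
This is impossible, since $\gamma<\Re h_*$.

\emph{Case 2: the operator is $G$, and $k_Nx_N^2$ is bounded.} Then $x_*=0$, and we may assume that $\lambda_N/k_N\to\lambda_*\in Q$. Put
\[
V_N(X,\mathsf z)=v_N(X/\sqrt{k_N},\ z_N+\mathsf z/k_N)\big/v_N(x_N,z_N).
\]
Now \eqref{ratio} gives $|V_N|\le C\exp(\gamma X^2/2+\Im(\zeta\cdot\mathsf z)+o(1))$, with $\gamma<\Re h_*$. Dividing the equation by $k_N$ shows that, locally,
\[
|X|^{-\beta}\partial_X|X|^\beta\partial_XV_N=O(1+\beta/|X|).
\]
Hence $\partial_XV_N$ is locally bounded up to $X=0$. Under \Hb\ we integrate as in \eqref{integr}, and the constant of integration vanishes because $V_N$ is bounded and $\beta\geq1$. We obtain a nonzero limit $Y(X)e^{-i\zeta\cdot\mathsf z}$ with
\[
-Y''-\frac\beta XY'+h_*^2X^2Y=\lambda_*Y,\qquad |Y|\le Ce^{\gamma X^2/2}.
\]
This holds on $(0,\infty)$ under \Hb, and on $\mathbb R$ under \Hi. In the latter case, passing to the even or odd part, we may assume that $Y$ has a parity.

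Let $\mathsf M$ be Kummer's function. Under \Hb, or if $Y$ is even, $Y$ is a multiple of the first function below. If $Y$ is odd, it is a multiple of the second:
\[
e^{-h_*X^2/2}\,\mathsf M\Big(\frac{\cc}4-\frac{\lambda_*}{4h_*},\frac{\cc}2,h_*X^2\Big),\qquad
Xe^{-h_*X^2/2}\,\mathsf M\Big(\frac34-\frac{\lambda_*}{4h_*},\frac32,h_*X^2\Big).
\]
Unless $-a$ is a nonnegative integer, $\mathsf M(a,b,t)\sim e^tt^{a-b}\,\Gamma(b)/\Gamma(a)$ as $t\to\infty$ along a ray in $\{\Re t>0\}$ \cite[\S13.7]{NIST}. The bound on $Y$ therefore forces $\lambda_*\in h_*[\cc,\infty)$. This contradicts $\lambda_*\in Q$.
\end{proof}

\begin{proposition}\label{prop:slow}
Let $\mathcal U$ be a neighborhood of $K_\Psi$, let $(\lambda,\xi)$ be allowed, and let $v,F,M$ be as in Lemma \ref{lem:crude}. Then $v$ extends to a solution in $\Hol(\{\Psi<0\})$. For every $\delta>0$, on every compact subset of $\{\Psi<0\}$,
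\[
|v|\le Ce^{\xi(\Psi-\min\Psi+\delta)}M,
\]
with $C$ independent of $\lambda,\xi,v,F$.
\end{proposition}

\begin{proof}
By Lemma \ref{lem:crude}, there is $r_0>0$ such that $v$ extends near $K_\Psi\cap\{r\le r_0\}$, with bound $Ce^{\delta\xi}M$. Take $N$ from Lemma \ref{lem:max}. Once the extension to $\Omega_0$ is known, the estimate follows from that lemma by letting $\tau\uparrow0$.

It remains to prove the extension, and here constants may depend on $\lambda,\xi,v,F$. Let $\tau_*\le0$ be the largest level such that $v$ extends to $\Omega_{\tau_*}$. Suppose that $\tau_*<0$. Let $(x_0,z_0)$ satisfy $\Psi(x_0,z_0)=\tau_*$ and $r(z_0)>0$. Since $Z_R$ is Stein, there are holomorphic vector fields $Y_1,\dots,Y_n$ on $Z_R$ that are independent at $z_0$. For small $\theta\in\mathbb C^n$, the map $\Gamma_\theta=e^{\theta_1Y_1}\circ\dots\circ e^{\theta_nY_n}$ is defined near $K_\Psi$. Expand
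\[
v\circ\Gamma_\theta=\sum\theta^{\mathbf a}v_{\mathbf a},\qquad F\circ\Gamma_\theta=\sum\theta^{\mathbf a}F_{\mathbf a},\qquad \Gamma_\theta^*P_\lambda=P_\lambda+\sum_{\mathbf a\neq0}\theta^{\mathbf a}P^{(\mathbf a)} .
\]
Each $P^{(\mathbf a)}$ is $\kappa^2$ times a second-order operator in $z$ with coefficients $O(C^{|\mathbf a|})$, plus a potential bounded by $C^{|\mathbf a|}(1+\beta/\kappa)$. The weight $w$ varies by a bounded factor on balls of radius $c/k$ in $z$, for small $c$. The Cauchy estimates on these balls give
\[
\|P^{(\mathbf a)}u/\mathsf e\|_\tau\le C^{|\mathbf a|}\|u\|_\tau,\qquad\text{uniformly in }\tau .
\]

For $\tau<\tau_*$, the set $\Omega_\tau$ is relatively compact in $\Omega_{\tau_*}$, so $n_l=\sum_{|\mathbf a|=l}\|v_{\mathbf a}\|_\tau$ is finite. Apply Lemma \ref{lem:max} to the equation $P_\lambda v_{\mathbf a}=F_{\mathbf a}-\sum_{0\ne\mathbf b\le\mathbf a}P^{(\mathbf b)}v_{\mathbf a-\mathbf b}$. This gives
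\[
n_l\le C^{l+1}+\sum_{j=1}^lC^jn_{l-j}.
\]
Thus $n_l\le C_1^{l+1}$, with $C_1$ independent of $\tau<\tau_*$. The series for $v\circ\Gamma_\theta$ therefore converges on a fixed polydisc, locally uniformly on $\Omega_{\tau_*}$.

We use it at $(x,z_1)$, where $x$ is near $x_0$ and $z_1$ lies just before $z_0$ on its radial curve. This continues $v$ to a neighborhood of $(x_0,z_0)$. The equation persists, by analytic continuation of its integrated form in $x$. Real points of $\{\Psi=\tau_*\}$ are covered by Lemma \ref{lem:crude}. By compactness, $v$ extends to $\Omega_\tau$ for some $\tau>\tau_*$, a contradiction.
\end{proof}

If $v$ and $F$ depend holomorphically on $\lambda$, then so does the extension. This follows from its local boundedness, from uniqueness of continuation, and from the theorems of Montel and Morera.

\subsection{The Cauchy problem under a fast barrier}

Here $P_\lambda$ is associated with $G$. Let $\Phi$ be a fast barrier. Under \Hb\ set $x_-=0$. Under \Hi\ set $x_-=-2\epsilon$, and put $\Phi(x,z)=\Phi(0,z)+c_0x$ for $x<0$. Let
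\[
\mathcal D=\{x\geq x_-,\ \Phi<0\}.
\]
The sections of $\mathcal D$ shrink as $x$ increases. If $\mathcal N$ is a neighborhood of $\{\Phi(0,\cdot)\le0\}$, then $\mathcal D\subset I\times\mathcal N$ for small $\epsilon$.

\begin{proposition}\label{prop:fast}
Let $\epsilon$ be small. For every bounded $F\in\Hol(\mathcal D)$ there is a solution $v=\mathcal S(\lambda)F\in\Hol(\mathcal D)$ of $P_\lambda v=F$, linear in $F$ and entire in $\lambda$. On each compact subset of $\mathcal D$,
\[
|v|+|\partial_xv|\le Ce^{C|\lambda|^{2/3}}\sup|F| .
\]
Under \Hi, $v=\partial_xv=0$ at $x=x_-$.
\end{proposition}

\begin{proof}
Define $w$, $k$ and the norm $\|\cdot\|$ on $\mathcal D$ by \eqref{weights}, with $\rho=-\Phi$ and $\xi=|\lambda|^{2/3}$. Let $\mathcal B$ be the Banach space of functions in $\Hol(\mathcal D)$ of finite norm. As a set, it does not depend on $\lambda$. Put
\[
Ju(x,z)=\int_{x_-}^x|t|^{-\beta}\int_{x_-}^t|t'|^\beta u(t',z)\,dt'\,dt .
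\]
We must solve $v-JB_\lambda v=-JF$.

For large $N$, the Cauchy estimates give $w|B_\lambda u|\le C(k^2x^2+k^{3/2}+\beta/|x|)\|u\|$. Also, $k\geq N/C$, $k$ increases with $x$, and $\partial_x(w^{-1})\geq c_0kw^{-1}$. Hence $\int_{x_-}^xk^jw^{-1}\le c_0^{-1}k^{j-1}w^{-1}$ for $j=1,2$. For the term $\beta/|x|$, the inner integration in $J$ gives at most $w^{-1}\le CN^{-1}kw^{-1}$. It follows that
\begin{equation}\label{volterra}
w|JB_\lambda u|\le C\big(x^2+x_-^2+N^{-1/2}\big)\|u\|,
\end{equation}
with $C$ independent of $N,\lambda,\epsilon$. In particular, $JB_\lambda$ is bounded on $\mathcal B$. Fix $x_1>0$ with $Cx_1^2\le1/8$, and take $2\epsilon\le x_1$.

We claim that, for some $N$,
\begin{equation}\label{below}
\|u\|\le N\|u-tJB_\lambda u\|\qquad\text{for all }u\in\mathcal B,\ t\in[0,1],\ \lambda\in\mathbb C .
\end{equation}
Otherwise there are $u_N,t_N,\lambda_N$ with $\|u_N\|=1$ such that $v_N=t_NJB_{\lambda_N}u_N$ satisfies $\|u_N-v_N\|\le1/N$. Choose $(x_N,z_N)$ where $w|v_N|\geq1/2$. By \eqref{volterra}, $x_N\geq x_1$ for large $N$.

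Rescale the equation $x^{-\beta}\partial_xx^\beta\partial_xv_N=t_NB_{\lambda_N}u_N$ as in Case 1 of Lemma \ref{lem:max}. Along a subsequence, $t_N\to t$, and the rescaled $u_N$ and $v_N$ have a common limit $Y(X)e^{-i\zeta\cdot\mathsf z}$. It satisfies
\[
Y''=th_*^2Y,\qquad Y(0)=1,\qquad |Y(X)|\le2e^{\gamma X}\quad(X\in\mathbb R),
\]
where $\gamma=\partial_x\Phi(x_*,z_*)/x_*>\Re h_*$. No nonzero solution decays this fast as $X\to-\infty$. This proves \eqref{below}.

By the method of continuity in $t$, the operator $1-JB_\lambda$ is invertible on $\mathcal B$, and its inverse has norm at most $N$. The operator is affine in $\lambda$, so the inverse is entire. Since $\|JF\|\le Ce^{C\xi}\sup|F|$, we obtain the bound for $v$. The bound for $\partial_xv$ follows from $v=J(B_\lambda v-F)$.
\end{proof}

\section{Spectral analysis}\label{sec:spec}

In this section we fix $\vartheta\in(0,1)$ and $\tau>0$ such that
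\begin{equation}\label{model}
r+\vartheta s-\tau\quad\text{is a slow barrier.}
\end{equation}
Since $h(0,z,2i\partial r)=1$, this holds for $\vartheta=1/2$ and all small $\tau$. Under \eqref{iso}, it holds whenever $\tau<\min(R,\vartheta L^2/2)$.

\subsection{Growth of eigenfunctions}

\begin{proposition}\label{prop:growth}
For every $\delta>0$, on every compact subset of $\{r+\vartheta s<\tau\}$,
\[
|u|\le Ce^{\lambda((r+\vartheta s)/\cc+\delta)}\|u\|_{L^2}\qquad\text{for all }\lambda\geq1,\ u\in\mathcal H_\lambda .
\]
If $\cc T\geq\tau$, then $e^{-TG}u_0\in\Hol(\{r+\vartheta s<\tau\})$ for every $u_0\in L^2$.
\end{proposition}

\begin{proof}
Apply Proposition \ref{prop:slow} to $\phi_j$, with $Q=[0,c']$ and $\xi=\lambda_j/c'$, where $c'<\cc$ is close to $\cc$. Then sum the eigenfunction expansions, using \eqref{count}.
\end{proof}

\subsection{Optimality at every complex point}

\begin{proposition}\label{prop:opt}
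Let $0<r(z_0)<\tau$ and $T>0$. Suppose that on a neighborhood $\mathcal V$ of $(0,z_0)$ one has $|u|\le Ce^{T\lambda}\|u\|_{L^2}$, for all $\lambda$ and all $u\in\mathcal H_\lambda$. Then $\cc T\geq r(z_0)$.
\end{proposition}

\begin{proof}
Write $z_0=\exp_{y_0}(ib_0e_0)$, and suppose that $d=b_0-\cc T>0$. Fix a small $\delta>0$. Let $\xi$ be large, let $\lambda=(1+\delta)\cc\xi$, and let $u\in\mathcal H_\lambda$ have norm one. For $|x|\le\xi^{-1/3}$,
\[
\xi^{-1}\log|u|\le r+C\delta\ \text{ on }\{r\le b_0\},\qquad \xi^{-1}\log|u|\le b_0-d+C\delta\ \text{ on }\mathcal V,
\]
with $C$ independent of $\delta$.

Let $\gamma$ be the geodesic with initial unit vector $(y,e)$ close to $(y_0,e_0)$. For small $t_0$, consider the rectangle $|t|\le t_0$, $0\le b\le b_0$. The function $\xi^{-1}\log|u(x,\gamma(t+ib))|-b-C\delta$ is subharmonic and nonpositive there, and it is at most $-d$ on the top side. We compare it with the harmonic function
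\[
-d\,\cos\Big(\frac{\pi t}{2t_0}\Big)\frac{\sinh(\pi b/2t_0)}{\sinh(\pi b_0/2t_0)} .
\]
This gives $d'\in(0,1)$, independent of $\delta$, such that
\begin{equation}\label{hopf}
|u(x,\exp_y(ibe))|\le e^{\xi((1-d')b+C\delta)},\qquad0\le b\le b_0,\quad (y,e)\text{ near }(y_0,e_0).
\end{equation}

Take normal coordinates at $y_0$ in which $e_0$ is the first basis vector, and set
\[
\psi_\xi=c_\xi\,\chi_0(\xi^{1/3}x)\,e^{-\xi x^2/2}\,\chi(y)\,e^{-i\xi y_1-\xi|y|^2/2}.
\]
Here $\chi_0$ and $\chi$ are cutoffs with small support, equal to $1$ near $0$. The constant $c_\xi$ normalizes $\psi_\xi$ in $L^2$, and it grows polynomially in $\xi$.

In the integral $\langle u,\psi_\xi\rangle$, move $y$ to $z=y+ibe_0$, where $b=b_1\chi_2(y)$. The cutoff $0\le\chi_2\le1$ equals $1$ near $0$ and is supported in a small ball where $\chi=1$. If this ball and $b_1$ are small, then \eqref{hopf} applies at the displaced points, $r(z)\le(1+d'/2)b$, and $b\le d'/2$. Up to $C\delta$, the exponent of the integrand divided by $\xi$ is then at most
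\[
(1-d')\Big(1+\frac{d'}2\Big)b-b+\frac{b^2}2-\frac{|y|^2}2\le-\frac{d'b}4-\frac{|y|^2}2\le-c_1<0 .
\]
The constant $c_1$ does not depend on $\delta$. For $\delta$ small, the projection of $\psi_\xi$ on $\mathcal H_\lambda$ therefore tends to zero. Consequently
\[
\langle G\psi_\xi,\psi_\xi\rangle\geq(1-o(1))(1+\delta)\cc\xi .
\]
On the other hand, $V$ contributes only $O(\xi^{1/2})$ to this energy, and \eqref{P} gives
\[
\langle G\psi_\xi,\psi_\xi\rangle\sim\frac{\int2\xi^2x^2e^{-\xi x^2}|x|^\beta dx}{\int e^{-\xi x^2}|x|^\beta dx}=(1+\beta)\xi=\cc\xi .
\]
This is a contradiction.
\end{proof}

\section{Proofs of the theorems}\label{sec:proofs}

\subsection{Barriers built from the rays}\label{sec:rays}

\begin{lemma}\label{lem:S}
Let $\delta>0$. If $s_0$ and $\|f\|_{C^2}$ are small, there is a continuous function $S$ on $\{0\le s\le s_0,\ r\le s_0/2\}$, of class $C^1$ where $r>0$, such that:
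\begin{enumerate}[label=(\roman*)]
\item $S=s-f$ where $r=0$, and $\partial_sS=\Re h(\sqrt{2s},z,2i\partial S)$ where $r>0$;
\item at $z=\exp_y(ibe)$, the covector $2i\partial S$ is $\delta$-close to the real covector dual to $e$;
\item $\{S(0,\cdot)=0\}$ is the set of endpoints $z(0)$ of the rays issued from $\Sigma$.
\end{enumerate}
\end{lemma}

\begin{proof}
We impose \eqref{init} at an arbitrary height $s'\in(0,2s_0]$. Its solutions are $\zeta=t\eta-i\,df(y)$, where $\eta$ is a real $\sigma_0$-unit covector and $t$, close to $1$, is given by the implicit function theorem. Let $e$ be the vector dual to $\eta$. Fix $s\in[0,s_0]$, and put $b=s'-s\in(0,s_0]$. In a chart, the ray at height $s$ is
\[
z=y+i\int_s^{s'}\partial_\zeta h\,ds''=y+ib\,(e+\mathcal E).
\]
Along the ray, $(z,\zeta)-(y,\eta)$ is $O(s_0+\|f\|_{C^2})$ in the $C^1$ norm with respect to $(y,\eta)$. Moreover $\partial_{s'}(z,\zeta)=O(s'^{-1/2})$, and $b\le s'$. Hence $\mathcal E$, $\partial_{y,\eta}\mathcal E$ and $b\,\partial_b\mathcal E$ are all $O(\sqrt{s_0}+\|f\|_{C^2})$.

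Write $z=\exp_{y'}(ib'e')$. By these bounds, the map $(\log b,y,e)\mapsto(\log b',y',e')$ is uniformly $C^1$-close to the identity on $\{b\le s_0\}$. It is thus a diffeomorphism onto a set containing $\{0<b'\le s_0/2\}$. We may therefore define $S(s,z)=s'-f(y)$. This function is $C^1$ for $r>0$. Since $b$ and $b'$ are comparable, it extends continuously by $s-f$ to $r=0$. Property (iii) holds by construction.

Pull back the form $\Theta=\zeta\,dz+ih\,ds$ to the parameters $(s,s',y,\eta)$. By \eqref{ray} and Euler's identity $\zeta\cdot\partial_\zeta h=h$, its $ds$ component vanishes. For any other parameter $\theta$, the same identity gives
\[
\frac d{ds}(\zeta\cdot\partial_\theta z)=i\,\partial_zh\cdot\partial_\theta z-i\,\zeta\cdot\partial_\theta(\partial_\zeta h)=0 .
\]
So $\Theta$ is determined by its restriction to $\{s=s'\}$, where $\Im\Theta=ds'-df$ by \eqref{init}. Therefore $dS=\Im\Theta$. This means that $2i\partial S=\zeta$ and $\partial_sS=\Re h$, which proves (i) and (ii).
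\end{proof}

For Theorem \ref{thm:main}, we fix $\delta$ and $s_0$ small, and shrink $L$ and $R$ to $\sqrt{2s_0}$ and $s_0/2$. We then take $\epsilon_0\le s_0/100$ small. By (ii), the derivative of $S$ along radial curves lies in $[3/4,4/3]$. Also $\Re h(x,z,\zeta)\geq7/8$ for all $x\in I$, whenever $\zeta$ is one of the covectors $2i\partial S(s,z)$ or $2i\partial r(z)$. In particular, \eqref{model} holds for $\vartheta=1/2$ and $\tau<s_0/2$. Writing $D=D(\Sigma)$, we have
\begin{equation}\label{D}
D=\max\{r(z):S(0,z)\le0\}\le\tfrac43\epsilon_0 .
\end{equation}
For $0<|\theta|\le\epsilon_0$, set
\[
\Psi_\theta=S(s,z)-\frac{|\theta|}{2s_0}\,s-\theta\quad(x\geq0),\qquad \Psi_\theta=S(0,z)+\tfrac34s-\theta\quad(x\le0).
\]
By (i) and the bounds just stated, $\Psi_\theta$ is a slow barrier, and $\Psi_\theta\geq S(0,z)+\frac34s-\theta$ everywhere.

\subsection{Upper bounds in Theorems \ref{thm:main} and \ref{thm:surf}}

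Fix $T_1>0$. We call an entire function $H$ with values in a Banach space \emph{admissible} if
\[
\|H(\lambda)\|\le C\exp\big(T_1\max(\Re\lambda,0)+C|\lambda|^{2/3}\big).
\]

\begin{lemma}\label{lem:moment}
Suppose that for every $u_0\in L^2$ there is an admissible $H$, with values in $L^2(\omega)$, such that $e^{-TG}u_0+H(\lambda)\in\operatorname{Ran}(G-\lambda)$ for all $\lambda$. Then $T(\omega)\le T+2T_1$.
\end{lemma}

\begin{proof}
Let $\chi\geq0$ be a Gevrey function of order $5/4$, supported in $[0,T_1]$, with integral one. Its transform $\widehat\chi(\lambda)=\int e^{\lambda t}\chi\,dt$ is at least $1$ on $[0,\infty)$, and
\[
|\widehat\chi(\lambda)|\le C\exp\big(T_1\max(\Re\lambda,0)-c|\lambda|^{4/5}\big).
\]
Apply the hypothesis to $\widehat\chi(G)^{-1}u_0$. By the Paley-Wiener theorem, $\widehat\chi H=\int_0^{2T_1}e^{\lambda t}\mathsf u(t)\,dt$ for some $\mathsf u\in L^2((0,2T_1)\times\omega)$. Since $\phi_j$ is orthogonal to $\operatorname{Ran}(G-\lambda_j)$,
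\[
\langle e^{-TG}u_0,\phi_j\rangle+\int_0^{2T_1}e^{\lambda_jt}\langle\mathsf u(t),\phi_j\rangle\,dt=0\qquad\text{for all }j .
\]
Thus the control $\mathsf u$ drives $e^{-TG}u_0$ to zero in time $2T_1$. We conclude by duality.
\end{proof}

\begin{lemma}\label{lem:source}
Let $\Psi$ be a slow barrier with $\omega\not\subset K_\Psi$, and let $\mathcal N$ be open with $Z\subset\mathcal N\Subset\{\Psi(0,\cdot)<0\}$. Suppose that $u_1\in L^2$ extends to an element of $\Hol(\mathcal U)$, for a neighborhood $\mathcal U$ of $K_\Psi$. Then, for every small $\epsilon$, there are admissible functions $H$ and $F$ such that
\[
u_1+H(\lambda)+m^{-2}F(\lambda)\in\operatorname{Ran}(G-\lambda)\qquad\text{for all }\lambda .
\]
Here $H$ has values in $L^2(\omega)$. The values of $F$ are bounded elements of $\Hol(I\times\mathcal N)$, with the supremum norm, and they vanish for $|x|\geq2\epsilon$.
\end{lemma}

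\begin{proof}
Choose a ball $\omega_0\Subset\omega\setminus K_\Psi$. By Section \ref{sec:reg}, a control $\mathsf u$ supported in $\omega_0$ drives $u_1$ to zero in time $T_1$ for $\widetilde G$. Let $\widetilde u$ be the trajectory, and set
\[
U(\lambda)=\int_0^{T_1}e^{\lambda t}\widetilde u\,dt,\qquad H(\lambda)=\int_0^{T_1}e^{\lambda t}\mathsf u\,dt .
\]
These functions are admissible in $L^2$, and $(\widetilde G-\lambda)U=u_1+H$. Moreover $H$ vanishes near $K_\Psi$. Apply Proposition \ref{prop:slow} to $\widetilde G$, with $\xi=|\lambda|^{2/3}$. It shows that $U$ is admissible for the supremum norm on compact subsets of $\{\Psi<0\}$. By the equation and the Cauchy estimates, so is $\partial_xU$.

For small $\epsilon$, the set $\{|x|\le2\epsilon\}\times\overline{\mathcal N}$ is such a compact subset. Let $\chi_0(x)$ equal $1$ near $[-\epsilon,\epsilon]$ and vanish for $|x|\geq2\epsilon$. Then $(1-\chi_0)U|_{\M}$ belongs to the domain of $G$, and
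\[
(G-\lambda)(1-\chi_0)U=u_1+H-\chi_0u_1-[G,\chi_0]U .
\]
We take $F=-m^2(\chi_0u_1+[G,\chi_0]U)$.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:main}]
Let $\theta>0$ be small, and let $\cc T=D+4\theta$. We take $u_1=e^{-TG}u_0$ and $\Psi=\Psi_{2\theta}$.

\emph{Step 1: reduction to a source near $Z$.} Let $(x,z)\in K_\Psi$, so that $S(0,z)+\frac34s\le2\theta$. Let $b\le D$ be the parameter at which $S(0,\cdot)$ vanishes on a radial curve through $z$. If $r\geq b$, then $S(0,z)\geq\frac34(r-b)$. If $r\le b$, then $S(0,z)\geq\frac43(r-b)$. In both cases,
\[
r+s/2\le D+3\theta .
\]
By Proposition \ref{prop:growth}, $u_1$ therefore extends near $K_\Psi$. The real points of $K_\Psi$ with $x\geq0$ satisfy $s\le f+3\theta$, so $\omega\not\subset K_\Psi$ by (a). We apply Lemma \ref{lem:source} with $\mathcal N=\{S(0,\cdot)<3\theta/2\}$.

\emph{Step 2: a fast barrier.} Put $S_0=s-f\circ\pi$, so that $S\geq S_0$, with equality exactly where $r=0$. Choose a smooth function $\mathsf g$ on $[0,\infty)$, constant near $0$, with $0\le\mathsf g'\le1$ and $t\le\mathsf g(t)\le t+\theta/2$. Then
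\[
\Phi=S_0+\mathsf g(S-S_0)+\frac{\theta x}{4L}-\theta
\]
is $C^1$, and $\Phi\geq S-\theta$. Write $t=\mathsf g'(S-S_0)$, $\zeta=2i\partial S$ and $\zeta_0=2i\partial S_0=O(\epsilon_0)$. We have
\[
\partial_x\Phi=x\big(1-t+t\Re h(\zeta)\big)+\frac\theta{4L},\qquad2i\partial\Phi=t\zeta+(1-t)\zeta_0 .
\]
For any covector $\zeta'$, one has $\Re h(t\zeta+\zeta')\le t\Re h(\zeta)+C|\zeta'|$. If $|\zeta'|$ is small compared with $t$, this holds because $h$ is smooth and homogeneous near real covectors. Otherwise the left side is $O(|\zeta'|)$. We use this with $\zeta'=(1-t)\zeta_0$. For $\epsilon_0$ small, it shows that $\Phi$ is a fast barrier. Moreover $\{\Phi(0,\cdot)\le0\}\subset\mathcal N$, and $\Phi\le s-f-\theta/4$ at real points.

\emph{Step 3: removal of the source.} Take $\epsilon$ small, and let $v=\mathcal S(\lambda)F(\lambda)$ be given by Proposition \ref{prop:fast}. Under \Hi, extend $v$ by zero to $x\le-2\epsilon$. Then $P_\lambda v=F$ on a real neighborhood of the set $\{x\le0\}\cup\{s\le f\}$. By (a), there is a cutoff $\chi$ supported in this neighborhood and equal to $1$ near the set, with $d\chi$ supported in $\omega$.

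The function $\chi v$ is Lipschitz, it belongs to the domain of $G$, and
\[
(G-\lambda)(\chi v)=m^{-2}F+[G,\chi]v .
\]
Hence $u_1+H-[G,\chi]v\in\operatorname{Ran}(G-\lambda)$. By Proposition \ref{prop:fast}, $[G,\chi]v$ is admissible with values in $L^2(\omega)$. Lemma \ref{lem:moment} gives $T(\omega)\le T+2T_1$. We let $\theta$ and $T_1$ tend to zero.
\end{proof}

\begin{proof}[Proof of the upper bound in Theorem \ref{thm:surf}]
Write $z=y+ib$. Then $r=|b|$, and $\Re h(2i\partial\Psi)=|\partial_b\Psi|$ for any real $\Psi$. We may assume that $\omega$ contains a loop, so that $\overline s(\omega)<\tau_0$. Being open, $\omega$ then contains a point where $s>\overline s(\omega)$.

Take $\overline s(\omega)<\tau'<\tau<\cc T$, all close to $\overline s(\omega)$, and take $\vartheta$ close to $1$. By Proposition \ref{prop:growth}, Lemma \ref{lem:source} applies to $u_1=e^{-TG}u_0$ and $\Psi=r+\vartheta s-\tau$. It gives a source $F$ that is holomorphic near $\{|b|\le\tau'\}$.

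By compactness, $Z$ splits into finitely many closed arcs $I_j$ with disjoint interiors, for which there are loops $\Gamma_j\subset\omega$ with $s<\tau'$ on $\Gamma_j\cap\{y\in I_j\}$. Cauchy's formula gives $F=\sum_jF_j$ on $\{|b|<\tau'\}$, where
\[
F_j(x,z)=\frac1{2i\ell}\int_{\partial\{|\Im z'|<\tau'\}}\mathbf 1_{I_j}(\Re z')\,F(x,z')\cot\frac{\pi(z'-z)}{\ell}\,dz' .
\]
Each $F_j$ is holomorphic outside the two arcs $I_j\pm i\tau'$, and admissible on compact sets that avoid them.

Choose a smooth function $0<f_j<\tau_0$ with $\Gamma_j\subset\{s<f_j\}$ and $f_j<\tau'$ on $I_j$. For small $\delta>0$,
\[
\Phi_j=s+\sqrt{b^2+\delta^2}+\delta|x|-f_j(y)
\]
is a fast barrier on $\{x\geq0\}$. It is negative on $Z$ and on $\Gamma_j$, and $\{\Phi_j(0,\cdot)\le0\}$ avoids $I_j\pm i\tau'$. For $\epsilon$ small, Proposition \ref{prop:fast} gives a solution $v_j^+$ of $P_\lambda v_j^+=F_j$ on the real set $\{x\le0\}\cup\{\Phi_j<0\}$. Under \Hi\ it vanishes for $x\le-2\epsilon$, and exchanging the two sides gives a solution $v_j^-$ on $\{x\geq0\}\cup\{\Phi_j<0\}$. Under \Hb\ we set $v_j^-=0$.

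The loop $\Gamma_j$ separates the collar. Let $\chi_j$ vanish on the side of $\{x=L\}$ and equal $1$ on the other side, with a transition in a thin neighborhood of $\Gamma_j$ contained in $\omega\cap\{\Phi_j<0\}$. Under \Hb\ we take $\epsilon$ so small that $\chi_j=1$ for $x\le2\epsilon$. Then
\[
(G-\lambda)\big(\chi_jv_j^++(1-\chi_j)v_j^-\big)=m^{-2}F_j+[G,\chi_j](v_j^+-v_j^-).
\]
The last term is admissible with values in $L^2(\omega)$. We sum over $j$ and apply Lemma \ref{lem:moment} as before.
\end{proof}

\subsection{Lower bounds in Theorems \ref{thm:main} and \ref{thm:surf}}

\begin{lemma}\label{lem:lower}
Assume \eqref{model}. Let $\Psi$ be a slow barrier with $K_\Psi\cap\overline\omega=\emptyset$. If $\Psi(0,z_0)<0$ and $0<r(z_0)<\tau$, then $\cc\,T(\omega)\geq r(z_0)$.
\end{lemma}

\begin{proof}
The values $h(0,z,2i\partial\Psi)$ on $K_\Psi$ are bounded and have real part at least $c_0$. They thus lie in a sector $\{|\arg h|<\theta_0\}$ with $\theta_0<\pi/2$. For $\mathsf u\in L^2(\omega)$ and $t>0$,
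\[
e^{-tG}\mathsf u=\frac1{2\pi i}\int_{|\arg\lambda|=\theta_0}e^{-t\lambda}(G-\lambda)^{-1}\mathsf u\,d\lambda ,
\]
with the appropriate orientation. The resolvent is bounded on this contour.

Apply Proposition \ref{prop:slow} to $(G-\lambda)^{-1}\mathsf u$, with $F=0$, $\xi=\delta|\lambda|$ and $Q=e^{\pm i\theta_0}[0,1/\delta]$. On compact subsets of $\{\Psi<0\}$, the extension is bounded by $C_\delta e^{C\delta|\lambda|}\|\mathsf u\|$, where $C$ does not depend on $\delta$. For small $\delta$ the integral converges there. Hence $e^{-tG}\mathsf u$ extends to $\{\Psi<0\}$. On a fixed neighborhood $\mathcal V$ of $(0,z_0)$ it is bounded by $C\|\mathsf u\|$, uniformly for $t$ bounded away from zero.

Suppose that the system is observable in time $T$, and let $T'>T$. By duality, each $u_0$ has a null control with $\|\mathsf u\|_{L^2((0,T)\times\omega)}\le C\|u_0\|$. Thus
\[
e^{-T'G}u_0=-\int_0^Te^{-(T'-t)G}\mathsf u(t)\,dt,\qquad\text{and so}\qquad\sup_{\mathcal V}|e^{-T'G}u_0|\le C\|u_0\| .
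\]
For $u\in\mathcal H_\lambda$, take $u_0=e^{T'G}u$. This gives $\sup_{\mathcal V}|u|\le Ce^{T'\lambda}\|u\|$. By Proposition \ref{prop:opt}, $\cc T'\geq r(z_0)$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:main}]
Take $\Psi=\Psi_{-\theta}$ with $\theta>0$ small. The real points of $K_\Psi$ satisfy $s\le f-\theta/2$ if $x\geq0$, and $s\le\frac43f$ if $x\le0$. By (b), they lie outside $\overline\omega$. Lemma \ref{lem:lower} gives $\cc\,T(\omega)\geq r(z_0)$ whenever $S(0,z_0)<-\theta$. We let $\theta\to0$, and use \eqref{D} and the radial monotonicity of $S$.
\end{proof}

\begin{proof}[Proof of the lower bound in Theorem \ref{thm:surf}]
Let $0<s_1<\min(\underline s(\omega),\tau_0)$. Choose $y_0$ such that the segment $\{y=y_0,\ s\le s_1\}$ misses $\overline\omega$. For $\vartheta\in(0,1)$ and $C_0>0$, the function
\[
\Psi=|b|+\vartheta(s-s_1)+C_0\Big(1-\cos\frac{2\pi(y-y_0)}\ell\Big)
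\]
is a slow barrier. For large $C_0$, $K_\Psi$ misses $\overline\omega$. Apply Lemma \ref{lem:lower} with $\tau=\vartheta s_1$ and $z_0=y_0+ib$, where $0<b<\vartheta s_1$. This gives $\cc\,T(\omega)\geq\vartheta s_1$, and the bound follows.
\end{proof}

\begin{proof}[Proof of Corollary \ref{cor:strip}]
Take $f=a^2/2$ in Theorem \ref{thm:main}. Along a ray, $(z,\zeta)=(y,t\eta)+O(a^2)$, with $|\eta|_{\sigma_0}=1$. Since $\partial_\zeta h$ is homogeneous of degree zero,
\[
z(0)=y+i\int_0^ax\,\partial_\zeta h(x,y,\eta)\,dx+O(a^4).
\]
The integral equals $\frac{a^2}2(e+O(a))$, where $e$ is dual to $\eta$. Its length therefore equals its pairing with $\eta$, up to $O(a^4)$. By Euler's identity,
\[
r(z(0))=\int_0^ax\,|\eta|_{\sigma_x}\,dx+O(a^4)=\frac{a^2}2-\frac{a^3}6\,\partial_x\sigma_x|_{x=0}(e,e)+O(a^4).
\]
It remains to maximize over $(y,e)$.
\end{proof}

\section{Open problems}\label{sec:open}

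For $n\geq2$, Theorem \ref{thm:main} concerns hypersurfaces close to $Z$. Section \ref{sec:ext} needs no smallness, only the existence of barriers. It would be interesting to know what replaces $D(\Sigma)$ when the rays form caustics or reach complex singularities of the metric.

Under \Hi\ with $n\geq2$, we do not compute the exact time when both sides of $Z$ are observed at nearly equal distances. On surfaces we used Cauchy's formula to share the source between the two sides, and this step has no direct analogue in several complex variables.

Finally, we do not decide observability at the minimal time itself, and the two bounds of Theorem \ref{thm:surf} may differ for general open sets.

\end{document}
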